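\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{hypH}{Hypothesis (H)}
\newtheorem*{hypM}{Hypothesis (M)}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}\par\nopagebreak}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\EQ}{\mathbb E^{\mathbb Q}}
\newcommand{\V}{\mathbf V}
\newcommand{\X}{\mathsf X}
\newcommand{\m}{\mathfrak m}
\newcommand{\Mb}{\overline M}
\newcommand{\dd}{\mathrm d}
\newcommand{\D}{\mathrm D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
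\DeclareMathOperator{\supp}{supp}

\title{Continuity of the conditioned Lyapunov spectrum of stochastic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Lyapunov spectrum of an irreducible hypoelliptic stochastic differential equation, on a closed manifold or conditioned to stay in a bounded domain, depends continuously on the coefficients. This holds in every dimension, for every exponent and for multiplicative noise, with no assumption on the motion of tangent directions. It is the counterpart, for nonlinear stochastic flows, of the theorem of Avila, Eskin and Viana on i.i.d.\ matrices with compact support. The proof combines a finite-time lower bound for Markov cocycles with a random time change that makes the linearised flow bounded. We deduce that conditioned finite-time Lyapunov exponents converge uniformly in the coefficients.
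\end{abstract}

\maketitle

\section{Introduction}

Stochastic bifurcation theory reads changes of stability from the signs of Lyapunov exponents \cite{Arnold}. Under unbounded noise these exponents average over the whole state space and miss local changes. Engel, Lamb and Rasmussen \cite{ELR} therefore conditioned the dynamics to remain in a bounded region, and Breden and Engel \cite{BE} used the resulting exponent to detect a transition to chaos. Castro, Chemnitz, Chu, Engel, Lamb and Rasmussen \cite{CCC} then constructed the whole conditioned spectrum. They work with the $Q$-process, the system conditioned to survive forever, and need no hypothesis on the projective process.

For these numbers to locate bifurcations, they must depend continuously on the system. Otherwise an arbitrarily small modelling error could turn a positive exponent into a negative one. The multiplicative ergodic theorem gives only upper semicontinuity of the sums $\Lambda_1+\dots+\Lambda_j$. The classical continuity argument \cite{FK,Hen} needs an irreducibility property of the linearised flow. That property can fail for uncoupled, skew-product and symmetric systems, which are the usual starting points of a bifurcation analysis. In this paper we prove continuity without it.

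Let $\Mb$ be a compact connected smooth submanifold of a Euclidean space, of dimension $d$, with interior $M$ and smooth, possibly empty, boundary $\partial M$. For smooth vector fields $\V=(V_0,\dots,V_m)$ on $\Mb$ consider
\begin{equation}\label{sde}
\dd X_t=V_0(X_t)\,\dd t+\sum_{i=1}^mV_i(X_t)\circ\dd W^i_t ,
\end{equation}
absorbed at the hitting time $\tau$ of $\partial M$, and let $\varphi_t$ be its flow. Our assumptions concern only the one-point motion.

\begin{hypH}\leavevmode
\begin{itemize}
\item[(H1)] The fields $V_1,\dots,V_m$ and the iterated brackets of length at least two of $V_0,\dots,V_m$ span the tangent space at every point of $\Mb$.
\item[(H2)] At every point of $\partial M$, one of $V_1,\dots,V_m$ is transversal to $\partial M$.
\item[(H3)] At some time $t_*>0$, the transition density of the absorbed process is positive on $M\times M$.
\end{itemize}
\end{hypH}

Conditions (H1) and (H3) hold if $V_1,\dots,V_m$ and their own brackets span \cite{Bony}. So (H) covers the equations of \cite{CCC} when the data are smooth and the bracket condition holds up to the boundary. It also covers every elliptic equation.

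Let $\Q_x$ be the law of the $Q$-process started at $x$, and let $\nu$ be its stationary law. With $s_1\ge\dots\ge s_d$ denoting singular values, the conditioned Lyapunov exponents are the $\Q_\nu$-almost sure limits
\[
\Lambda_i(\V)=\lim_{t\to\infty}\tfrac1t\log s_i(\D\varphi_t),\qquad i=1,\dots,d .
\]
If $\partial M=\emptyset$, these are the usual Lyapunov exponents of the flow.

\begin{mtheorem}[Continuity of the conditioned Lyapunov spectrum]\label{A}
The set of $\V$ satisfying Hypothesis \textup{(H)} is open in the $\mathcal C^\infty$ topology, and $\Lambda_1,\dots,\Lambda_d$ are continuous on it.
\end{mtheorem}

Thus the conditions $\Lambda_i>0$ and $\Lambda_i<0$ persist under perturbation, and every path from one to the other contains a system with $\Lambda_i=0$. The perturbation may break any symmetry. It may add new sources of noise, since some $V_i$ may vanish in the limit. It may also deform the domain, since a diffeomorphism close to the identity turns this into a change of $\V$.

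Theorem \ref{A} follows from a statement about arbitrary linear equations
\begin{equation}\label{lin}
\dd\Phi_t=A_0(X_t)\Phi_t\,\dd t+\sum_{i=1}^mA_i(X_t)\Phi_t\circ\dd W^i_t,\qquad\Phi_0=I,
\end{equation}
with smooth coefficients $A_i:\Mb\to\R^{n\times n}$.

\begin{mtheorem}[Linear equations driven by a conditioned diffusion]\label{B}
Let $\V$ satisfy Hypothesis \textup{(H)} and let $A_0,\dots,A_m$ be arbitrary. If $\V^k\to\V$ and $A^k_i\to A_i$ in $\mathcal C^\infty$, then all Lyapunov exponents of \eqref{lin} under the $Q$-process converge.
\end{mtheorem}

This includes linear Stratonovich equations with constant coefficients: let $X$ be an independent Brownian motion on a circle. No H\"older modulus is possible, even in that case. In a planar example solved in \cite{CGG}, the top exponent is of order $1/\log(1/\eps)$ in a coupling constant $\eps$.

Continuity also shows that the observation time needed to approximate the spectrum stays bounded near degenerate systems.

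\begin{mtheorem}[Uniform convergence of finite-time Lyapunov exponents]\label{C}
Let $\mathcal K$ be a compact set of $\V$ satisfying Hypothesis \textup{(H)}. Then for $i=1,\dots,d$,
\[
\lim_{t\to\infty}\ \sup_{\V\in\mathcal K}\ \sup_{x\in M}\ \E_x\Big[\,\big|\tfrac1t\log s_i(\D\varphi_t)-\Lambda_i(\V)\big|\ \Big|\ \tau>t\Big]=0 .
\]
\end{mtheorem}

The closest earlier work concerns products of matrices. For i.i.d.\ matrices with compact support, continuity without irreducibility is due to Bocker and Viana \cite{BV} in dimension two and to Avila, Eskin and Viana \cite{AEV} in all dimensions. Moduli of continuity in that setting are studied in \cite{TV} and, recently, in \cite{Bar,BSTV}. In dimension two, Malheiro and Viana \cite{MV} treated finite Markov chains, and Backes, Brown and Butler \cite{BBB} treated cocycles with holonomies. Ledrappier and Young \cite{LY} proved stability under perturbations that are themselves non-degenerate. For equations on $\R^d$ without absorption, Liu and Zhang \cite{LZ} give continuity statements under hypotheses of a different kind, which we do not use.

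The results on matrices do not apply to \eqref{lin}, for two reasons. First, the matrices are driven by a process with a continuum of states, and that process is itself perturbed. Some randomness of the driving is needed, since over a rotation the exponents can jump even in the $\mathcal C^\infty$ topology \cite{WY}. Second, $\Phi_1$ is unbounded and is not uniformly close to its perturbation. Kifer \cite{K82} showed that matrices of arbitrarily small probability can change the exponents by a fixed amount.

The obstruction to continuity is an invariant subbundle $E$ with slow growth \cite{FK,K86}, called the equator in \cite{AEV}. One must show that the perturbed system spends little time near it. We take from \cite{AEV} the idea of an induction on the dimension of subspaces close to $E$. In place of their Margulis functions and recouplings we use a second moment argument. We release a new subspace near $E$ at every time step and count those that have not yet escaped. Two of them cannot both stay long, because their span escapes. This gives a finite-time criterion for bounded Markov cocycles. To apply it to \eqref{lin}, we sample the flow at stopping times at which the matrix is surely bounded and the position still has a bounded density.

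Section \ref{s2} fixes the setting and states the criterion, which is proved in Section \ref{s3}. Section \ref{s4} constructs the equator and gives a discrete-time continuity theorem. Theorems \ref{A} and \ref{B} are proved in Section \ref{s5}, and Theorem \ref{C} in Section \ref{s6}. The appendix contains the estimates on the $Q$-process.

\section{General setting and main results}\label{s2}

For $B\in\mathrm{GL}_n(\R)$ put $\Gamma(B)=\log\max\{\|B\|,\|B^{-1}\|\}$. This function is non-negative and subadditive under products.

\subsection{Absorbed diffusions and the $Q$-process}

Let $\V$ satisfy (H), and let $\V^k\to\V$ and $A_i^k\to A_i$ in $\mathcal C^\infty$. The index $k=\infty$ refers to the limit, and we drop $k$ when no confusion can arise. A linear change of time multiplies all exponents by one constant, so we assume $t_*=1/3$.

Let $\rho$ be a smooth function on $\Mb$, positive in $M$ and comparable to the distance to $\partial M$. If there is no boundary, let $\rho=1$. Let $\m$ be the probability measure proportional to $\rho^2\,\mathrm{vol}$.

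\begin{proposition}\label{Qproc}
After finitely many $k$ are discarded, $\V^k$ satisfies \textup{(H)} and the following hold, with constants independent of $k$ and of $x\in M$.
\begin{itemize}
\item[(i)] There are $\beta_k\in[0,C]$ and continuous functions $\eta_k$ with $C^{-1}\rho\le\eta_k\le C\rho$ such that the $Q$-process $\Q_x=\lim_{u\to\infty}\Pb_x(\,\cdot\mid\tau>u)$ is given, up to time $t$, by
\begin{equation}\label{Qdens}
\dd\Q_x=e^{\beta t}\,\frac{\eta(X_t)}{\eta(x)}\,\mathbf 1_{\{\tau>t\}}\,\dd\Pb_x .
\end{equation}
Moreover $\Pb_x(\tau>1)\le C\rho(x)$.
\item[(ii)] There is $\zeta\ge1$ such that $\Q_x(X_t\in\cdot)\le C(t\wedge1)^{-\zeta}\,\m$ for $t>0$. For $t\ge1$ we also have $\Q_x(X_t\in\cdot)\ge C^{-1}\m$.
\item[(iii)] Let $\Psi$ solve an equation of the form \eqref{lin} whose coefficients have $\mathcal C^1$ norm at most $c$. Then for $q\ge1$ and $t\le1$,
\[
\EQ_x\Big[\sup_{s\le t}\Gamma(\Psi_s)^q\Big]\le C_{q,c}\,t^{q/4},\qquad \E_x[\Gamma(\Psi_1);\tau>1]\le C_c .
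\]
\item[(iv)] If $x^k\to x\in M$, the law of $(X_1,\Phi_1)$ under $\Q^k_{x^k}$ converges weakly to its law under $\Q^\infty_x$.
\end{itemize}
\end{proposition}

The proof is in the appendix. By (ii), the $Q$-process has a unique stationary law $\nu$, which is comparable to $\m$, and it is ergodic. By (iii), the multiplicative ergodic theorem applies, as in \cite{CCC}.

\subsection{Markov cocycles}

A \emph{Markov cocycle} on a Polish space $\X$ is a probability kernel $K$ from $\X$ to $\X\times\mathrm{GL}_n(\R)$. It generates a sequence $(x_j,B_j)_{j\ge1}$ in which $(x_{j+1},B_{j+1})$ has law $K(x_j,\cdot)$ given the past $\mathcal F_j$. We write $\Pb_x$ for its law when $x_0=x$, $\bar K$ for the kernel of the chain $(x_j)$, and $B^{(j)}=B_j\cdots B_1$. Given a stationary law $\pi$ of $\bar K$, the top exponent is
\[
\chi(K)=\lim_{j\to\infty}\tfrac1j\E_\pi\log\|B^{(j)}\|=\inf_j\tfrac1j\E_\pi\log\|B^{(j)}\| .
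\]

Let $E(x)$ be a measurable family of subspaces of $\R^n$ of constant dimension less than $n$. Let $\Pi(x)$ be the orthogonal projection onto $E(x)$, and put $\Pi^\perp=I-\Pi$. Fix $\lambda\in\R$. A step from $x$ to $y$ with matrix $B$ is \emph{$(L,\delta,g)$-good} for a unit vector $w\perp E(x)$ if
\begin{equation}\label{good}
\|B\|<e^{(\lambda+\delta)L},\qquad\|B\Pi(x)\|<e^{(\lambda-g)L},\qquad|\Pi^\perp(y)Bw|>e^{(\lambda-\delta)L}.
\end{equation}
In applications one step represents about $L$ units of time.

\begin{proposition}[Finite-time criterion]\label{crit}
Fix $n\ge1$, $H\ge1$, $\kappa\ge1$, $g\in(0,1]$ and $\delta\in(0,g/10]$. There are $p>0$, $L_0$ and numbers $\eps(L)>0$ with the following property. Let $L\ge L_0$, $\eps\le\eps(L)$ and $|\lambda|\le\kappa$. Suppose that for every $x\in\X$:
\begin{itemize}
\item[(C1)] $\bar K(x,\cdot)\le H\pi$;
\item[(C2)] $\Gamma(B_1)\le\kappa L$ and $\|\Pi^\perp(x_1)B_1\Pi(x)\|\le\eps$, $\Pb_x$-almost surely;
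\item[(C3)] for each unit $w\perp E(x)$, the first step is $(L,\delta,g)$-good for $w$ with probability at least $1-p$.
\end{itemize}
Then $\chi(K)\ge(\lambda-5\delta)L$.
\end{proposition}

The criterion will be applied to sequences $K_k$, $k\in\mathbb N\cup\{\infty\}$, of the following kind.

\begin{hypM}\leavevmode
\begin{itemize}
\item[(M1)] There are $H$ and a probability measure $\m$ of full support with $H^{-1}\m\le\bar K_k(x,\cdot)\le H\m$ for all $k,x$.
\item[(M2)] $\sup_{k,x}\E^k_x[\Gamma(B_1)^2]<\infty$.
\item[(M3)] The map $x\mapsto K_\infty(x,\cdot)$ is weakly continuous, and $K_k(x^k,\cdot)\to K_\infty(x,\cdot)$ weakly whenever $x^k\to x$.
\end{itemize}
\end{hypM}

By (M1), each $\bar K_k$ has a unique stationary law $\pi_k$, with $H^{-1}\m\le\pi_k\le H\m$, and the stationary sequence is ergodic. Let $\supp K$ be the closure of $\bigcup_x\{x\}\times\supp K(x,\cdot)$.

\begin{theorem}[Discrete time]\label{disc}
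Assume \textup{(M)}. Suppose that $\supp K_\infty$ is compact and that each of its neighbourhoods contains $\supp K_k$ for all large $k$. Then all Lyapunov exponents of $K_k$ converge to those of $K_\infty$.
\end{theorem}

When $\X$ is a point, this is the theorem of \cite{AEV}. Our proof does not use that theorem.

\begin{example}[Random maps with absorption]
Let $M\subset\R^d$ be a bounded domain, and let $f$ be $\mathcal C^1$ near $\Mb$ with invertible derivative. Consider $x_{j+1}=f(x_j)+\xi_j$ with non-degenerate i.i.d.\ Gaussian $\xi_j$, absorbed outside $M$. The transition density is continuous and positive on $\Mb\times\Mb$. Hence its principal eigenfunction is positive and depends continuously on $f$. The $Q$-process with $B_{j+1}=\D f(x_j)$ then satisfies (M) on $\X=\Mb$, with support $\{(x,y,\D f(x)):x,y\in\Mb\}$. So the conditioned spectrum is continuous in $f$ for the $\mathcal C^1$ topology.
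\end{example}

\section{Return times of subspaces}\label{s3}

In this section we prove Proposition \ref{crit}. Put $a=3\delta$ and $J=2\kappa+1$. For $x\in\X$ and a non-zero subspace $F\subset\R^n$ define
\[
\alpha(x,F)=\max\{|\Pi^\perp(x)v|:v\in F,\ |v|=1\},\qquad \ell(x,F)=-\tfrac1L\log\alpha(x,F)\in[0,\infty].
\]
We call $\ell$ the \emph{depth} of $F$. It is large when all of $F$ is close to $E(x)$. Write $F_j=B^{(j)}F$, and abbreviate $\ell(x_j,F_j)$ to $\ell(F_j)$, and likewise for $\alpha$. The \emph{return time} of $F$ is
\[
T(F)=\inf\{j\ge0:\ell(F_j)\le a\}.
\]

Each statement below involves a bound $b\ge a$ on the depth. It is asserted when $p$ and $1/L$ are small in terms of $b,n,H,\kappa,g,\delta$, and $\eps$ is small in terms of these and $L$. Constants depend only on $b,n,H,\kappa,g,\delta$. In particular, \emph{they do not depend on $p$, $L$ or $\eps$}. Only finitely many values of $b$ are used in the end.

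\begin{lemma}\label{one}
For every $x$ and every non-zero subspace $F$:
\begin{itemize}
\item[(i)] almost surely, if one of $\ell(F),\ell(F_1)$ is at most $b$, then the other is at most $b+J$;
\item[(ii)] if $\ell(F)\le b$, then $\ell(F_1)\le\max\{\ell(F)-g/2,\,a\}$ with probability at least $1-p$;
\item[(iii)] $\E_x\#\{j<T(F):\ell(F_j)\le b\}\le C$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $B=B_1$. By (C2), unit vectors of $BE(x)$ lie within $\eps e^{\kappa L}$ of $E(x_1)$. The two spaces have the same dimension, so the same holds with their roles exchanged. Hence $\|\Pi^\perp(x)B^{-1}\Pi(x_1)\|\le\eps e^{2\kappa L}$. It follows that
\[
\alpha(F_1)\le e^{2\kappa L}\alpha(F)+\eps e^{3\kappa L},\qquad\alpha(F)\le e^{2\kappa L}\alpha(F_1)+\eps e^{3\kappa L},
\]
which gives (i).

Let $v$ be a unit vector with $\alpha:=|\Pi^\perp(x)v|\ge e^{-bL}$. If the step is good for $\Pi^\perp(x)v/\alpha$, then
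\begin{equation}\label{grow}
|\Pi^\perp(x_1)Bv|\ge\alpha e^{(\lambda-\delta)L}-\eps\ge\tfrac12\alpha e^{(\lambda-\delta)L}
\end{equation}
and $|Bv|\le e^{(\lambda-g)L}+\alpha e^{(\lambda+\delta)L}$. Choosing $v\in F$ with $\alpha=\alpha(F)$, we get
\[
\ell(F_1)\le\max\{\ell(F)-g+\delta,\,2\delta\}+L^{-1}\log4 .
\]
This gives (ii).

Let $j_0=\lceil2b/g\rceil$. By (ii), a subspace of depth at most $b$ returns within $j_0$ steps with probability at least $(1-p)^{j_0}\ge\frac12$. The strong Markov property gives (iii) with $C=2j_0$.
\end{proof}

A rare step may push a subspace so deep that Lemma \ref{one}(ii) no longer applies. The next result shows that this costs only a bounded time on average.

\begin{proposition}\label{return}
Let $1\le r\le n$ and $b\ge a$. There is a constant $C(r,b)$ such that $\E_xT(F)\le C(r,b)$ whenever $\dim F=r$ and $\ell(x,F)\le b$.
\end{proposition}

\begin{proof}
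We use downward induction on $r$. For $r=n$ the depth is zero, so $T=0$. Let $r<n$, and assume the statement in dimension $r+1$ for every $b$. The proof has four steps.

\step{1}{If $\dim G=r+1$, $\ell(G)\le b$ and $\sigma$ is a bounded stopping time, then}
\begin{equation}\label{occ}
\E_x\#\{j<\sigma:\ell(G_j)>a\}\le C+C'p\,\E_x\sigma .
\end{equation}

The initial excursion to depths greater than $a$ has mean length at most $C=C(r+1,b)$. A later excursion starts at a time $j+1$ with $\ell(G_j)\le a<\ell(G_{j+1})$. By Lemma \ref{one}, this has conditional probability at most $p$ given $\mathcal F_j$, and then $\ell(G_{j+1})\le a+J$. So that excursion has conditional mean length at most $C'=C(r+1,a+J)$. Summing over $j<\sigma$ gives \eqref{occ}. This argument works in any dimension in which the proposition is known.

\step{2}{If $\dim F=\dim F'=r$, $\ell(x,F)\le b$ and $\ell(x,F')\ge b+1$, then}
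\begin{equation}\label{pair}
\E_x[T(F)\wedge T(F')]\le C .
\end{equation}

Choose a unit vector $v\in F$ with $|\Pi^\perp(x)v|\ge e^{-bL}$. Comparing $v$ with its orthogonal projection onto $F'$ gives
\[
\dist(v,F')\ge e^{-bL}-e^{-(b+1)L}\ge e^{-(b+1)L}.
\]
So $G=F'+\R v$ has dimension $r+1$ and depth at most $b$. Put $v_j=B^{(j)}v$ and
\[
Y_j=\frac1L\log\frac{\dist(v_j,F_j')}{|v_j|}\le0 .
\]
Then $Y_0\ge-b-1$, and $Y_{j+1}-Y_j\ge-2\kappa$ by (C2).

Let $b_0=2J+1$. Call the time $j$ \emph{regular} if $\ell(G_j)\le a$, $\ell(F_j)>b_0$ and $\ell(F'_j)>b_0$. At a regular time, choose measurably a unit vector $w\in G_j$ with $|\Pi^\perp(x_j)w|\ge e^{-aL}$. Note that $w\notin F_j'$. Write $B=B_{j+1}$, and suppose the next step is good for the normalisation of $\Pi^\perp(x_j)w$. This has conditional probability at least $1-p$.

By Lemma \ref{one}(i), $\ell(F'_{j+1})>b_0-J$. Together with \eqref{grow}, this gives
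\begin{align*}
\dist(Bw,F'_{j+1})&\ge|\Pi^\perp(x_{j+1})Bw|-\alpha(F'_{j+1})|Bw|\\
&\ge\tfrac12e^{(\lambda-4\delta)L}-e^{-(\kappa+2)L}\ge\tfrac14e^{(\lambda-4\delta)L}.
\end{align*}
The quotient $G_j/F_j'$ is one-dimensional and $\dist(w,F'_j)\le1$. Therefore
\[
\frac{\dist(v_{j+1},F'_{j+1})}{\dist(v_j,F_j')}=\frac{\dist(Bw,F'_{j+1})}{\dist(w,F_j')}\ge\tfrac14e^{(\lambda-4\delta)L}.
\]
On the other hand $v_j\in F_j$, so
\[
|v_{j+1}|\le\big(e^{(\lambda-g)L}+e^{(\kappa-b_0)L}\big)|v_j|\le2e^{(\lambda-g)L}|v_j| .
\]
Hence $Y_{j+1}-Y_j\ge g-4\delta-L^{-1}\log8\ge g/2$. For small $p$ we conclude that, at all times,
\[
\E[Y_{j+1}-Y_j\mid\mathcal F_j]\ge g/4-J\,\mathbf 1_{\{j\text{ is not regular}\}} .
\]

Let $\sigma=T(F)\wedge T(F')\wedge N$ with $N\in\mathbb N$. Apply \eqref{occ} to $G$, and Lemma \ref{one}(iii) with the bound $b_0$ to $F$ and $F'$. The mean number of non-regular times before $\sigma$ is then at most $C+C'p\,\E_x\sigma$. So
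\[
b+1\ge\E_x[Y_\sigma-Y_0]\ge(g/4-JC'p)\,\E_x\sigma-JC .
\]
Taking $p\le g/(8JC')$ and letting $N\to\infty$ proves \eqref{pair}.

\step{3}{Let $u_b(x)=\sup\{\E_x[T(F)\wedge N]:\dim F=r,\ \ell(x,F)<b\}$. Then $\int u_b\,\dd\pi\le C$, uniformly in $N$.}

The map $F\mapsto\E_x[T(F)\wedge N]$ is lower semicontinuous, and $\{F:\ell(x,F)<b\}$ is open and non-empty. So the supremum can be taken within a fixed countable dense set of subspaces. Thus $u_b$ is measurable, and there is a measurable choice $F(x)$ of depth less than $b$ with $\E_x[T(F(x))\wedge N]\ge u_b(x)/2$.

Take the stationary sequence $(x_j,B_j)_{j\in\mathbb Z}$. At each time $t$ release the subspace $F(x_t)$, and move it by $B_{t+1},B_{t+2},\dots$. Let $T_t$ be its return time, truncated at $N$. We say that particle $t$ is \emph{alive} at time $j$ if $t\le j<t+T_t$. This event belongs to $\mathcal F_j$.

Let $Z\le N$ be the number of particles alive at time $0$, and let $\mu=\E T_0$. By stationarity,
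\begin{equation}\label{little}
\E Z=\mu,\qquad \E\binom Z2=\sum_{s<0}\E\,\#\{j\ge0:\text{particles $s$ and $0$ are alive at time }j\}.
\end{equation}

We condition the last sum on $\mathcal F_0$. Only particles $s$ alive at time $0$ contribute. Those of depth at least $b+1$ at time $0$ contribute at most $C$ each, by Step 2, and their mean number is at most $\mu$.

Each of the others contributes at most $\E[T_0\mid\mathcal F_0]\le u_b(x_0)$. By Lemma \ref{one}(i), their number is at most $Z'$, the number of particles that are alive at time $-1$ and have depth at most $b+1+J$ at that time. Stationarity and Lemma \ref{one}(iii) give $\E Z'\le C$. Since $Z'$ is $\mathcal F_{-1}$-measurable, (C1) gives
\[
\E[Z'u_b(x_0)]\le H\,\E Z'\int u_b\,\dd\pi\le2HC\mu .
\]
Altogether
\[
\mu^2\le\E Z^2=\E Z+2\,\E\binom Z2\le(1+2C+4HC)\,\mu .
\]
Since $\mu$ is finite, it is bounded by a constant, and so is $\int u_b\,\dd\pi\le2\mu$.

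\step{4}{We complete the induction.}

If $\ell(x,F)\le b$, then $\ell(F_1)<b+J+1$. By the Markov property, (C1) and Step 3,
\[
\E_x[T(F)\wedge N]\le1+H\int u_{b+J+1}\,\dd\pi\le C .
\]
Letting $N\to\infty$ ends the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{crit}]
Let $x_0$ have law $\pi$, choose a unit vector $v\perp E(x_0)$ measurably, and put $v_j=B^{(j)}v$. By \eqref{grow} and (C2),
\[
\frac1L\,\E\Big[\log\frac{|v_{j+1}|}{|v_j|}\ \Big|\ \mathcal F_j\Big]\ge\lambda-4\delta-\frac{\log2}L-2\kappa\big(p+\mathbf 1_{\{\ell(\R v_j)>a\}}\big).
\]
Average over $j<N$, use \eqref{occ} in dimension one with $\sigma=N$, and let $N\to\infty$. We obtain
\[
\chi(K)/L\ge\lambda-4\delta-L^{-1}\log2-2\kappa(1+C')p .
\]
The right-hand side is at least $\lambda-5\delta$ when $p$ and $1/L$ are small.
\end{proof}

\section{The equator of a Markov cocycle}\label{s4}

Throughout this section we assume (M) and put $\lambda=\chi(K_\infty)$.

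\begin{lemma}\label{usc}
The finite-dimensional laws of the stationary sequences generated by $K_k$ converge weakly to those for $K_\infty$, and $\limsup_k\chi(K_k)\le\lambda$.
\end{lemma}

\begin{proof}
The measures $\pi_k\le H\m$ are tight. By (M3) every limit point is stationary for $\bar K_\infty$, so $\pi_k\to\pi_\infty$. Repeated use of (M3) gives the first claim. By (M2), $\E^k_{\pi_k}\log\|B^{(j)}\|$ converges for each $j$. Now take the infimum over $j$ after dividing by $j$.
\end{proof}

The next lemma is a continuous version of the first term of the Furstenberg--Kifer filtration \cite{FK,K86}. It concerns $K_\infty$ only. Let
\[
S=\{v\in\R^n:\limsup_j\tfrac1j\log|B^{(j)}v|<\lambda\},\qquad E(x)=\{v\in\R^n:\Pb_x(v\in S)=1\}.
\]

\begin{lemma}\label{equator}
The family $E$ is continuous, has constant dimension less than $n$, and satisfies $B_1E(x)=E(x_1)$ $\Pb_x$-almost surely for every $x$. There is $g\in(0,1]$ such that, for all $\delta>0$ and $x\in\X$,
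\[
\psi_L(x):=\sup_{w}\,\Pb_x\big((x,x_L,B^{(L)})\text{ is not $(L,\delta,2g)$-good for }w\big)\longrightarrow0\quad\text{as }L\to\infty .
\]
The supremum is over unit vectors $w\perp E(x)$.
\end{lemma}

\begin{proof}
By the multiplicative ergodic theorem \cite[Theorem 3.4.1]{Arnold}, the following hold almost surely for some $g\in(0,1]$:
\begin{itemize}
\item $S$ is a proper subspace, and $\frac1L\log\|B^{(L)}\|\to\lambda$;
\item $\limsup_L\frac1L\log\|B^{(L)}|_S\|<\lambda-2g$;
\item all singular values of the induced map $\R^n/S\to\R^n/B^{(L)}S$ grow at rate $\lambda$.
\end{itemize}
They hold under every $\Pb_x$, because the law of $x_1$ is absolutely continuous with respect to $\pi_\infty$.

\step{1}{$E$ is continuous and invariant.}

The space $E(x)$ is the kernel of the $\Pb_x$-mean of the orthogonal projection onto $S^\perp$, so it is measurable in $x$. The Markov property gives $B_1E(x)\subset E(x_1)$ almost surely. By ergodicity, $\dim E$ equals a constant $e<n$ almost everywhere. So for $\m$-almost every $x$, the random subspace $B_1^{-1}E(x_1)$ equals $E(x)$ almost surely.

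The law of $B_1^{-1}E(x_1)$ under $\Pb_x$ is weakly continuous in $x$. Indeed, by Lusin's theorem $E$ is continuous on a compact set whose complement has small $\m$-measure. By (M1), $x_1$ misses this set with uniformly small probability, and (M3) applies.

Since $\m$ has full support, this law is a Dirac mass at some $\widetilde E(x)$ for every $x$, and $\widetilde E$ is continuous. We have $E(x)\subset\widetilde E(x)$ by the inclusion above. The Markov property also gives $\widetilde E(x)\subset S$ almost surely. Hence $\widetilde E=E$.

\step{2}{If $v\notin E(x)$, then $\Pb_x(v\in S)=0$.}

Let $\phi_t(x)=\sup_w\Pb_x(\dist(w,S)<t)$, with $w$ ranging over unit vectors orthogonal to $E(x)$. This is measurable in $x$, as countably many $w$ suffice. By compactness of the sphere,
\[
\phi_t(x)\downarrow\phi(x):=\max_w\Pb_x(w\in S)<1\qquad\text{as }t\downarrow0 .
\]
If $v\notin E(x)$, then $B^{(j)}v\notin E(x_j)$, so $\Pb_x(v\in S\mid\mathcal F_j)\le\phi(x_j)$. The left-hand side tends to $\mathbf 1_{\{v\in S\}}$ by martingale convergence. By (M1), $\liminf_j\phi(x_j)<1$ almost surely. This proves the claim, and shows that $\phi=0$.

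\step{3}{We bound $\psi_L$.}

Since $E(x)\subset S$, the first two inequalities in \eqref{good}, with $2g$ in place of $g$, hold almost surely for large $L$. Since $E(x_L)\subset B^{(L)}S$,
\[
|\Pi^\perp(x_L)B^{(L)}w|\ge\dist(B^{(L)}w,B^{(L)}S)\ge e^{(\lambda+o(1))L}\dist(w,S),
\]
where the random term $o(1)$ does not depend on $w$. So $\limsup_L\psi_L(x)\le\phi_t(x)$ for every $t>0$. Step 2 concludes the proof.
\end{proof}

The functions $\psi_L$ are upper semicontinuous by (M3), hence measurable. We now pass to the perturbed cocycles, keeping the same $E$, $\lambda$ and $g$.

\begin{lemma}\label{persist}
Suppose also that, for every $\eps>0$,
\begin{equation}\label{dev}
\lim_{k\to\infty}\sup_x\Pb_x^k\big(\|\Pi^\perp(x_1)B_1\Pi(x)\|>\eps\big)=0 .
\end{equation}
Then for every $\delta>0$,
\[
\lim_{L\to\infty}\limsup_{k\to\infty}\,\sup_{x,w}\,\Pb^k_x\big((x,x_L,B^{(L)})\text{ is not $(L,\delta,g)$-good for }w\big)=0 .
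\]
\end{lemma}

\begin{proof}
Fix $L$, and take $x^k,w^k$ along a subsequence realising the upper limit. By (M1) and (M2), we may assume that $\Pi(x^k)\to\Pi_0$, that $w^k\to w$, and that the law of $(x_1,B_1)$ converges. By (M3), the law of $(x_j,B_j)_{j\le L}$ converges to that of a sequence whose steps after the first follow $K_\infty$.

In the limit, $x_1$ has law at most $H\m$ and $\E\,\Gamma(B_1)^2\le C$. By \eqref{dev} and the continuity of $E$, the matrix $B_1$ maps the range of $\Pi_0$ onto $E(x_1)$. So $w'=\Pi^\perp(x_1)B_1w$ has norm at least $e^{-\Gamma(B_1)}$. With $B'=B_L\cdots B_2$,
\[
B^{(L)}\Pi_0=B'\Pi(x_1)B_1\Pi_0,\qquad\Pi^\perp(x_L)B^{(L)}w=\Pi^\perp(x_L)B'w' .
\]
Suppose that $\Gamma(B_1)\le\sqrt L$ and that $(x_1,x_L,B')$ is $(L-1,\delta/2,2g)$-good for $w'/|w'|$. For large $L$, the inequalities \eqref{good} then hold for $B^{(L)}$, with $\Pi_0$ in place of $\Pi(x)$.

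These inequalities define an open set. So the upper limit in $k$ is at most $C/L+H\int\psi_{L-1}\,\dd\m$, where $\psi$ is defined with $\delta/2$. This tends to zero by Lemma \ref{equator}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{disc}]
The hypotheses pass to exterior powers, whose top exponents are the partial sums of the spectrum. By Lemma \ref{usc}, it therefore suffices to show $\liminf_k\chi(K_k)\ge\lambda$.

There is $\kappa\ge1$ such that $\Gamma(B)\le\kappa$ on $\supp K_k$ for $k=\infty$ and all large $k$. The continuous function $\|\Pi^\perp(y)B\Pi(x)\|$ vanishes on $\supp K_\infty$, so its supremum $\eps_k$ over $\supp K_k$ tends to zero. In particular \eqref{dev} holds. By induction on $L$,
\[
\|\Pi^\perp(x_L)B^{(L)}\Pi(x)\|\le Le^{\kappa L}\eps_k .
\]
Fix $\delta\le g/10$. Choose first $L$ and then $k$ large. The $L$-step cocycle of $K_k$ satisfies (C1) with constant $H^2$, (C2) by the last display, and (C3) by Lemma \ref{persist}. Proposition \ref{crit} gives $\chi(K_k)\ge\lambda-5\delta$.
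\end{proof}

\section{Application to stochastic flows}\label{s5}

\begin{proof}[Proof of Theorem \ref{B}]
Exterior powers of $\Phi$ solve equations of the form \eqref{lin}, so it suffices to treat the top exponent $\lambda^k$. Write $\lambda=\lambda^\infty$.

Let $K_k(x,\cdot)$ be the law of $(X_1,\Phi_1)$ under $\Q^k_x$. By Proposition \ref{Qproc}, these cocycles satisfy (M) on $\X=M$, and $\chi(K_k)=\lambda^k$. Lemma \ref{usc} gives $\limsup_k\lambda^k\le\lambda$. We prove the opposite bound in four steps. Let $E$ and $g$ be given by Lemma \ref{equator}. We write $V\Pi$ for the derivative of $\Pi$ along a vector field $V$.

\step{1}{The projection $\Pi$ extends smoothly to $\Mb$, and}
\begin{equation}\label{inf}
\Pi^\perp(A_i-V_i\Pi)\,\Pi=0,\qquad i=0,\dots,m .
\end{equation}

By Proposition \ref{Qproc}(iii) and the Borel--Cantelli lemma, growth rates along integer times and along real times agree. So the Markov property at time $t$ gives $\Phi_tE(x)\subset E(X_t)$, $\Q_x$-almost surely. Equality holds because the dimension is constant. By \eqref{Qdens}, it also holds $\Pb_x$-almost surely on $\{\tau>t\}$.

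Since $E$ is continuous, the paths that stay in $M$ up to time $t$ and violate this equality form an open null set. By the support theorem \cite{SV}, the equality holds along every trajectory that stays in $M$ and is obtained by replacing $W$ with a smooth control. Take the zero control, and then controls of increasing speed in a single coordinate direction. We find that $E$ is invariant under the local flow, within $M$, of each lifted field
\[
(x,v)\mapsto(V_i(x),A_i(x)v),\qquad i=0,\dots,m .
\]
Invariance for negative times follows by inversion.

By (H1) and Chow's theorem (see \cite[Chapter 2]{Jur}), each $x\in M$ is a value of a map
\[
(t_1,\dots,t_r)\mapsto e^{t_rV_{i_r}}\circ\dots\circ e^{t_1V_{i_1}}(x)
\]
at a point where this map is a submersion and all the flow lines used lie in $M$. Along this map, $E$ is the image of $E(x)$ under a matrix depending smoothly on $(t_1,\dots,t_r)$. So $E$ is smooth in $M$.

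Near a boundary point, some $V_i$ is transversal to $\partial M$, by (H2). There $E$ is the transport, along the lifted flow of $V_i$, of its restriction to an interior hypersurface. So it extends smoothly to $\Mb$. Differentiating $\Pi^\perp(x)v=0$ along the lifted flows gives \eqref{inf}.

\step{2}{We magnify the directions transversal to $E$.}

Let $\eps_k$ be $1/k$ plus the $\mathcal C^1$ distance between $(\V^k,A^k)$ and $(\V,A)$. For the $k$-th system put
\[
R=\Pi+\eps_k^{-1}\Pi^\perp,\qquad\widehat\Phi_t=R(X_t)\,\Phi_t\,R(X_0)^{-1}.
\]
Then $\widehat\Phi$ solves \eqref{lin} with coefficients $(RA^k_i+V_i^kR)R^{-1}$. Expand them in powers of $\eps_k$, using $R^{-1}=\Pi+\eps_k\Pi^\perp$ and $\Pi(V_i^k\Pi)\Pi=0$. The only term with a negative power is
\[
\eps_k^{-1}\,\Pi^\perp(A_i^k-V^k_i\Pi)\,\Pi .
\]
By \eqref{inf}, it is bounded in $\mathcal C^1$ uniformly in $k$. So Proposition \ref{Qproc}(iii) applies to $\Psi=\Phi\oplus\widehat\Phi$, with constants independent of $k$. Moreover
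\begin{equation}\label{magn}
\|\Pi^\perp(X_t)\Phi_t\Pi(X_0)\|=\eps_k\|\Pi^\perp(X_t)\widehat\Phi_t\Pi(X_0)\|\le\eps_ke^{\Gamma(\Psi_t)} .
\end{equation}
In particular \eqref{dev} holds, and Lemma \ref{persist} applies.

\step{3}{There are constants $\kappa,C,H$ with the following property. For every large integer $L$ and every $k$ there is a stopping time $\varsigma\in(0,L]$ such that, under each $\Q_x^k$,}
\begin{equation}\label{stop}
\Gamma(\Psi_\varsigma)\le\kappa L\ \text{ a.s.},\qquad\Q_x(\varsigma\ne L)\le C/L,\qquad H^{-1}\m\le\Q_x(X_\varsigma\in\cdot)\le H\m .
\end{equation}

Stopping as soon as $\Psi$ becomes large would give the first property, but could lose the third. We therefore stop in stages.

Let $C_1$ be a uniform bound for $\EQ_x\sup_{s\le1}\Gamma(\Psi_s)$. Stage $j\ge0$ has a duration $t_j$ and a budget $r_j$, given by
\[
t_0=L-1,\quad r_0=(C_1+1)L;\qquad t_j=2^{-j},\quad r_j=2^{-j/8}L\quad(j\ge1).
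\]
Stage $0$ starts at time $0$, and each later stage starts when the previous one ends. Suppose stage $j$ starts at time $s$. If $\Gamma(\Psi_t\Psi_s^{-1})$ reaches $r_j$ at some $t\le s+t_j$, the stage is \emph{aborted} at the first such $t$. Otherwise it is \emph{completed} at time $s+t_j$. In either case, stage $j$ ends at a time $e_j\le L-2^{-j}$.

Let $p_j$ be the probability that stage $j$ is aborted. For $j=0$, subadditivity bounds $\sup_{t\le L-1}\Gamma(\Psi_t)$ by a sum of $L-1$ terms, one for each unit interval. These terms have conditional means at most $C_1$ and bounded conditional variances, so Chebyshev's inequality gives $p_0\le C/L$. For $j\ge1$, the strong Markov property and Proposition \ref{Qproc}(iii) give $p_j\le C_q(2^{-j/8}/L)^q$. With $q=8(\zeta+1)$ we obtain
\begin{equation}\label{abort}
p_j\le C\,2^{-(\zeta+1)j}/L,\qquad j\ge0 .
\end{equation}
In particular, almost surely only finitely many stages are aborted.

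Let $\mathcal A$ be the event that some stage is aborted. On $\mathcal A$, let $\varsigma$ be the end of the first completed stage that directly follows an aborted one. Off $\mathcal A$, let $\varsigma=L=\lim_je_j$. This is a stopping time.

By subadditivity and path continuity, $\Gamma(\Psi_\varsigma)\le\sum_jr_j\le\kappa L$ with $\kappa=C_1+13$. By \eqref{abort}, $\Q_x(\mathcal A)\le C/L$.

On $\mathcal A$ there is an aborted stage $j$ with $\varsigma=e_j+2^{-j-1}$, and we also have $L-e_j\ge2^{-j}$. Apply the strong Markov property at $e_j$ and Proposition \ref{Qproc}(ii). This gives
\[
\Q_x(\mathcal A,\,X_\varsigma\in\cdot)+\Q_x(\mathcal A,\,X_L\in\cdot)\le C\sum_{j\ge0}p_j\,2^{\zeta(j+1)}\,\m\le\frac CL\,\m .
\]
So the laws of $X_\varsigma$ and $X_L$ differ by at most $(C/L)\m$. The law of $X_L$ lies between fixed positive multiples of $\m$. This proves the last part of \eqref{stop} for large $L$.

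\step{4}{We apply the criterion.}

Let $K$ be the Markov cocycle given by the law of $(X_\varsigma,\Phi_\varsigma)$ under $\Q_x^k$. By \eqref{stop}, it has a unique stationary law $\pi$, which is ergodic and comparable to $\m$, and (C1) holds with constant $H^2$. Note that $|\lambda|\le C_1\le\kappa$.

Fix $\delta\le g/10$, and let $p$, $L_0$ and $\eps(\cdot)$ be given by Proposition \ref{crit}. Choose $L\ge L_0$ so large that $\Q_x(\varsigma\ne L)\le p/2$ and the upper limit in Lemma \ref{persist} is less than $p/2$. Then (C3) holds for all large $k$. By \eqref{magn} and \eqref{stop}, (C2) holds as soon as $\eps_ke^{\kappa L}\le\eps(L)$. Hence
\[
\chi(K)\ge(\lambda-5\delta)L\qquad\text{for all large }k .
\]

Let $\varsigma_1<\varsigma_2<\cdots$ be the iterates of $\varsigma$. By the strong Markov property, $\Phi_{\varsigma_j}$ is the $j$-step product of $K$. Under $\Q_\pi$ we have $\varsigma_j/j\to\EQ_\pi\varsigma$ almost surely. We also have $\frac1t\log\|\Phi_t\|\to\lambda^k$ almost surely, since $\pi\ll\nu_k$. Therefore $\chi(K)=\lambda^k\,\EQ_\pi\varsigma$.

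Finally $|\EQ_\pi\varsigma-L|\le C$ and $|\lambda^k|\le C_1$. Thus $\liminf_k\lambda^k\ge\lambda-5\delta-C/L$. Since $L$ can be taken arbitrarily large and $\delta$ arbitrarily small, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Openness is part of Proposition \ref{Qproc}. Let $\Mb\subset\R^n$. Extend the vector fields to $\R^n$ by a continuous linear extension operator, and let $A_i$ be the derivative of the extension of $V_i$. The solution of \eqref{lin} maps $T_{X_0}M$ to $T_{X_t}M$, and its restriction is $\D\varphi_t$. The spectrum of $\Phi$ is the union, with multiplicities, of the spectrum of $\D\varphi$ and that of the quotient cocycle. By Proposition \ref{Qproc}(iii), both are bounded along any convergent sequence $\V^k$.

Now replace $A_0$ by $A_0-cP^\perp$, where $P^\perp(x)$ is the orthogonal projection onto the normal space at $x$. This leaves $\D\varphi_t$ unchanged and multiplies the quotient cocycle by $e^{-ct}$. For a fixed large $c$, the $d$ largest exponents of $\Phi$ are $\Lambda_1,\dots,\Lambda_d$ along the whole sequence. Theorem \ref{B} applies.
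\end{proof}

\section{Uniform convergence of finite-time Lyapunov exponents}\label{s6}

\begin{proof}[Proof of Theorem \ref{C}]
Fix $j$, and put $Z_t=\log\|\bigwedge^j\D\varphi_t\|$ and $\lambda^k=\sum_{i\le j}\Lambda_i(\V^k)$. By compactness and Theorem \ref{A}, it suffices to show that
\[
\E^k_{x^k}\big[\,|Z_{t_k}/t_k-\lambda^\infty|\ \big|\ \tau>t_k\big]\to0
\]
whenever $\V^k\to\V$, $t_k\to\infty$ and $x^k\in M$. Recall that $\D\varphi_t$ is a restriction of a solution of \eqref{lin}.

\step{1}{We reduce to the stationary $Q$-process.}

By Proposition \ref{Qproc}(i), $\Pb_x(\tau>t)$ is comparable to $e^{-\beta t}\eta(x)$ for $t\ge1$, uniformly in $k$ and $x$. Indeed, the constant function $1$ dominates a multiple of $\eta$, and $\Pb_x(\tau>1)\le C\eta(x)$.

Let $t\ge2$. By \eqref{Qdens}, on events up to time $t-1$ we have $\Pb_x(\,\cdot\mid\tau>t)\le C\Q_x$. By Proposition \ref{Qproc}(iii),
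\[
\E_x\big[\,|Z_t-Z_{t-1}|\ \big|\ \tau>t\big]\le C\,\frac{\Pb_x(\tau>t-1)}{\Pb_x(\tau>t)}\le C .
\]
Under $\Q_x$, adding or removing a time interval of bounded length changes $Z$ by a bounded amount in $L^1$. Also $X_1$ has law at most $C\nu_k$. So it suffices to prove that $Z_u/u\to\lambda^\infty$ in $L^1(\Q^k_{\nu_k})$ as $k$ and the integer $u$ tend to infinity together.

\step{2}{We bound both tails.}

All expectations are now under $\Q^k_{\nu_k}$. Fix $\delta>0$. As in Lemma \ref{usc}, there is an integer $L$ with $\E Z_L\le(\lambda^\infty+\delta)L$ for all large $k$.

By subadditivity, $Z_u$ is at most a sum of $\lfloor u/L\rfloor$ shifted copies of $Z_L$, plus a remainder bounded in $L^1$. By Proposition \ref{Qproc}(ii) and (iii), the covariances of these copies decay exponentially, uniformly in $k$. Hence
\[
\E(Z_u/u-\lambda^\infty)^+\le\delta+o(1).
\]
Subadditivity also gives $\E Z_u/u\ge\lambda^k$. Since $|z|=2z^+-z$,
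\[
\E|Z_u/u-\lambda^\infty|\le2\delta+o(1)+\lambda^\infty-\lambda^k .
\]
The last difference tends to zero by Theorem \ref{A}.
\end{proof}

\appendix
\section{Proof of Proposition \ref{Qproc}}

We follow the usual route through two-sided kernel bounds, as in \cite{CCV}, and keep track of the uniformity in $k$. Let $\mathcal L=V_0+\frac12\sum_{i\ge1}V_i^2$.

\step{1}{Interior estimates and convergence.}

Extend the coefficients beyond $\Mb$ by a continuous linear extension operator. Conditions (H1) and (H2) hold uniformly for large $k$. We use the following standard consequence of (H1) \cite{Hor,KS}. The absorbed process has a density $p^k_t(x,y)$ that is smooth on $M\times M$. It satisfies $p^k_t\le Ct^{-\zeta_0}$ for $t\le1$ and some $\zeta_0\ge0$. For fixed $t$, its derivatives are bounded on compact subsets of $M\times M$. The constants depend only on finitely many derivatives of the coefficients and on a lower bound in the spanning condition, so they are uniform in $k$.

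Drive all equations by the same Brownian motion, and let $x^k\to x\in M$. Then $(X^k,\Phi^k)\to(X,\Phi)$ in probability, locally uniformly in time. By (H2), the limit path leaves $\Mb$ immediately after $\tau$. By (H1), $\Pb_x(\tau=t)=0$. Hence
\begin{equation}\label{kill}
\mathbf 1_{\{\tau_k>t\}}\to\mathbf 1_{\{\tau>t\}}\quad\text{in probability}.
\end{equation}
Together with equicontinuity, this shows that $p_t^k\to p_t$ locally uniformly on $M\times M$.

\step{2}{A barrier.}

If $\partial M=\emptyset$, put $h=1$. Otherwise put $h=\rho e^{c\rho}$, where the smooth function $c$ equals $-\mathcal L\rho/\sum_{i\ge1}(V_i\rho)^2$ near $\partial M$ and is extended by a fixed cut-off. Then $h$ is comparable to $\rho$ and $\mathcal Lh=0$ on $\partial M$. So $|\mathcal Lh|\le Ch$, uniformly in $k$.

The martingale
\[
\frac{h(X_{t\wedge\tau})}{h(x)}\exp\Big(-\int_0^{t\wedge\tau}\frac{\mathcal Lh}h(X_s)\,\dd s\Big)
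\]
is bounded on finite time intervals and defines a Markov law $\Pb^h_x$. Under this law $\tau=\infty$, and the processes $W^i_t-\int_0^t(V_ih/h)(X_s)\,\dd s$ are independent Brownian motions. The generator is $\mathcal L^h=\mathcal L+\sum_{i\ge1}(V_ih/h)V_i$. By (H2),
\[
\mathcal L^h(h^2)\le C,\qquad\mathcal L^hh\ge C^{-1}h^{-1}-C .
\]
The first bound gives $\E^h_xh(X_t)\le h(x)+C\sqrt t$. Put $U_t=\int_0^th(X_s)^{-1}\dd s$. The second bound then gives $\E^h_xU_t\le C\sqrt t$ for $t\le1$, uniformly in $x$. By the Markov property,
\begin{equation}\label{kac}
\E^h_xU_t^q\le q!\,(C\sqrt t)^q,\qquad q\in\mathbb N,\ t\le1 .
\end{equation}

We draw two consequences. First, for $t\le1$,
\begin{equation}\label{up}
\Pb_x(\tau>t)\le\frac1t\int_0^t\Pb_x(\tau>s)\,\dd s\le\frac{Ch(x)}t\,\E_x^hU_t\le\frac{C\rho(x)}{\sqrt t}.
\end{equation}
Second, the martingale property gives $\E_x[h(X_{1/3});\tau>1/3]\ge C^{-1}h(x)$. By \eqref{up}, the part of this mean where $h(X_{1/3})$ is small is at most half of the lower bound. So there is a compact set $M_0\subset M$, independent of $k$, with
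\begin{equation}\label{low}
\Pb_x(\tau>1/3,\ X_{1/3}\in M_0)\ge C^{-1}\rho(x).
\end{equation}

\step{3}{Parts \textup{(i)}, \textup{(ii)} and \textup{(iv)}.}

The formal adjoint of $\mathcal L$ has the same second-order part, another drift and a bounded potential. Step 2 used only (H2). So \eqref{up} and \eqref{low} also hold for the kernel $p_t(x,y)$ with $x$ and $y$ exchanged. By (H3) and Step 1, $p^k_{1/3}\ge C^{-1}$ on $M_0\times M_0$ for large $k$. Split the time interval into three equal parts and use the Chapman--Kolmogorov equation. With $\zeta=\zeta_0+1$ we get
\begin{equation}\label{two}
p^k_t(x,y)\le Ct^{-\zeta}\rho(x)\rho(y)\quad(t\le1),\qquad p^k_1(x,y)\ge C^{-1}\rho(x)\rho(y).
\end{equation}
In particular $\V^k$ satisfies (H3).

Two-sided bounds of this form imply conditions (A1) and (A2) of \cite{CV}; see \cite{CCV}. So the absorbed semigroup has a bounded positive eigenfunction $\eta_k$, unique up to a scalar, with eigenvalue $e^{-\beta_kt}$. Moreover the $Q$-process exists and is given by \eqref{Qdens}. Normalise $\int\rho\eta_k\,\dd\mathrm{vol}=1$. By \eqref{two} at time one, $\eta_k$ is comparable to $e^{\beta_k}\rho$. The normalisation then bounds $\beta_k$. This proves (i). Part (ii) follows from \eqref{Qdens} and \eqref{two} for $t\le1$, and from the Markov property for $t>1$.

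The eigenvalue equation and Step 1 show that the $\eta_k$ are locally equicontinuous. Every limit point is a normalised positive eigenfunction for $k=\infty$. So $\eta_k\to\eta_\infty$ locally uniformly, and $\beta_k\to\beta_\infty$. Now (iv) follows from \eqref{Qdens}, \eqref{kill} and bounded convergence.

\step{4}{Part \textup{(iii)}.}

By (i), $\Q_x\le C\Pb^h_x$ on events up to time one. Let $\xi_t=\frac12\log(1+\|\Psi_t-I\|_{\mathrm{HS}}^2)$. By It\^o's formula, $\xi$ is a sum of integrals of bounded processes against $\dd t$ and the $\dd W^i$. Under $\Pb_x^h$ its martingale part has bounded integrands, and its drift is at most $C/h(X_t)$ in absolute value. The Burkholder--Davis--Gundy inequality and \eqref{kac} give
\[
\E_x^h\Big[\sup_{s\le t}\xi_s^q\Big]\le C_q\,t^{q/2},\qquad q>0,\ t\le1 .
\]
We have $\log\|\Psi_s\|\le C(\sqrt{\xi_s}+\xi_s)$. The inverse $\Psi^{-1}$ solves a linear equation with the same bounds on its coefficients, so it obeys the same estimate. This proves the first inequality in (iii). The same computation under $\Pb_x$, stopped at $\tau$, has bounded drift and proves the second. \qed

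\begin{thebibliography}{99}
\bibitem{Arnold} L. Arnold, \emph{Random Dynamical Systems}, Springer, 1998.
\bibitem{AEV} A. Avila, A. Eskin and M. Viana, Continuity of the Lyapunov exponents of random matrix products, arXiv:2305.06009.
\bibitem{BBB} L. Backes, A. Brown and C. Butler, Continuity of Lyapunov exponents for cocycles with invariant holonomies, \emph{J. Mod. Dyn.} 12 (2018).
\bibitem{BSTV} A. C. Barreto, A. S\'anchez, E. H. Y. Tall and M. Viana, H\"older regularity of the top Lyapunov exponent for random matrix products with low-dimensional equator, arXiv:2610.17153.
\bibitem{Bar} P. G. Barrientos, Pointwise H\"older continuity of Lyapunov exponents of random matrix products, arXiv:2610.12698.
\bibitem{BV} C. Bocker-Neto and M. Viana, Continuity of Lyapunov exponents for random two-dimensional matrices, \emph{Ergodic Theory Dynam. Systems} 37 (2017).
\bibitem{Bony} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, \emph{Ann. Inst. Fourier} 19 (1969).
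\bibitem{BE} M. Breden and M. Engel, Computer-assisted proof of shear-induced chaos in stochastically perturbed Hopf systems, \emph{Ann. Appl. Probab.} 33 (2023).
\bibitem{CCC} M. M. Castro, D. Chemnitz, H. Chu, M. Engel, J. S. W. Lamb and M. Rasmussen, The conditioned Lyapunov spectrum for random dynamical systems, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}; arXiv preprint, April 2022.
\bibitem{CCV} N. Champagnat, K. A. Coulibaly-Pasquier and D. Villemonais, Criteria for exponential convergence to quasi-stationary distributions and applications to multi-dimensional diffusions, \emph{S\'eminaire de Probabilit\'es XLIX}, Springer, 2018.
\bibitem{CV} N. Champagnat and D. Villemonais, Exponential convergence to quasi-stationary distribution and $Q$-process, \emph{Probab. Theory Related Fields} 164 (2016).
\bibitem{CGG} F. Comets, G. Giacomin and R. L. Greenblatt, Continuum limit of random matrix products in statistical mechanics of disordered systems, \emph{Comm. Math. Phys.} 369 (2019).
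\bibitem{ELR} M. Engel, J. S. W. Lamb and M. Rasmussen, Conditioned Lyapunov exponents for random dynamical systems, \emph{Trans. Amer. Math. Soc.} 372 (2019).
\bibitem{FK} H. Furstenberg and Y. Kifer, Random matrix products and measures on projective spaces, \emph{Israel J. Math.} 46 (1983).
\bibitem{Hen} H. Hennion, Loi des grands nombres et perturbations pour des produits r\'eductibles de matrices al\'eatoires ind\'ependantes, \emph{Z. Wahrsch. Verw. Gebiete} 67 (1984).
\bibitem{Hor} L. H\"ormander, Hypoelliptic second order differential equations, \emph{Acta Math.} 119 (1967).
\bibitem{Jur} V. Jurdjevic, \emph{Geometric Control Theory}, Cambridge University Press, 1997.
\bibitem{K82} Y. Kifer, Perturbations of random matrix products, \emph{Z. Wahrsch. Verw. Gebiete} 61 (1982).
\bibitem{K86} Y. Kifer, \emph{Ergodic Theory of Random Transformations}, Birkh\"auser, 1986.
\bibitem{KS} S. Kusuoka and D. Stroock, Applications of the Malliavin calculus, II, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 32 (1985).
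\bibitem{LY} F. Ledrappier and L.-S. Young, Stability of Lyapunov exponents, \emph{Ergodic Theory Dynam. Systems} 11 (1991).
\bibitem{LZ} Z. Liu and L. Zhang, Continuity of Lyapunov exponents for stochastic differential equations, arXiv:2410.02382.
\bibitem{MV} E. C. Malheiro and M. Viana, Lyapunov exponents of linear cocycles over Markov shifts, \emph{Stoch. Dyn.} 15 (2015).
\bibitem{SV} D. W. Stroock and S. R. S. Varadhan, On the support of diffusion processes with applications to the strong maximum principle, \emph{Proc. Sixth Berkeley Symp.}, vol.~III, 1972.
\bibitem{TV} E. H. Y. Tall and M. Viana, Moduli of continuity for the Lyapunov exponents of random $\mathrm{GL}(2)$-cocycles, \emph{Trans. Amer. Math. Soc.} 373 (2020).
\bibitem{WY} Y. Wang and J. You, Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles, \emph{Duke Math. J.} 162 (2013).
\end{thebibliography}

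\end{document}
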